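# One wave determines a spacetime

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kurylev, Lassas and Uhlmann showed that the source-to-solution map of a nonlinear wave equation, measured near a world line, determines the conformal structure of a causal diamond. Their data consist of infinitely many experiments performed in the same region of spacetime. We prove that one experiment suffices, in every dimension d ≥ 3 and on every globally hyperbolic spacetime. The source is an explicit Cᵐ function that depends on neither the manifold, the metric nor the nonlinearity. For power nonlinearities we recover the metric and the coefficient up to a conformal change of variables. We also show that the uniqueness statement fails for every C^∞ source.

## 1. Introduction

Consider the equation

$$\Box_g u+N(x,u)=f,\qquad \Box_g=\operatorname{div}_g\operatorname{grad}_g, \tag{1}$$

on a globally hyperbolic spacetime. An observer chooses f and records u near a world line, and wants to find the surrounding geometry. In a time-dependent spacetime an experiment cannot be repeated, because the second run would probe a different region. We therefore ask whether a single source determines the spacetime.

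### Previous results

*Infinitely many sources.* Kurylev, Lassas and Uhlmann [KLU] recovered the conformal class for N = a(x)u² and d = 4 from the responses to all small sources. Lassas, Uhlmann and Wang [LUW] treated general nonlinearities for d = 4; see also [CLZ]. Feizmohammadi, Lassas and Oksanen [FLO] treated N = u^κ, κ ≥ 3, in all dimensions d ≥ 3. Nursultanov, Oksanen and Tzou [NOT] reduced the receiver to a single point, still with infinitely many sources. For the linear equation, Oksanen, Rakesh and Salo [ORS] use finitely many one-parameter families of plane waves, under geometric hypotheses that hold when one metric is close to Minkowski.

*One source.* Helin, Lassas and Oksanen [HLO] recovered the scattering relation of a time-independent metric. Feizmohammadi and Kian [FK] recovered a time-dependent potential in the linear equation on Minkowski space, and left the extension to Lorentzian manifolds for future work. Kian, Li, Liu and Yamamoto [KLLY] recovered time-independent coefficients and metrics in linear diffusion equations. Alberti, Sanna and Santacesaria [ASS] allow nonlinear equations, but require the unknown to lie in a finite-dimensional class.

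To my knowledge, no earlier result determines a general time-dependent metric from finitely many sources.

### New results

Fix integers m ≥ d ≥ 3. Let V = (−1,1)ᵈ, with axis μ(s) = (s,0,…,0). Let 𝓑 be the closure of $C_c^\infty(V;\mathbb R)$ in $C^m(\mathbb R^d)$.

A **system** (M,g,N) consists of the following.

- A smooth, connected, time-oriented, globally hyperbolic manifold (M,g) of dimension d. A chart identifies a neighbourhood of $\overline V$ with an open subset of M, and μ is future-directed timelike.
- A function $N\in C^\infty(M\times\mathbb R;\mathbb R)$ such that

$$\text{for every }(x,z)\text{ there is }l\ge2\text{ with }\partial_z^lN(x,z)\ne0. \tag{N}$$

A **wave with source f** is a real continuous function u on M that solves (1) in distributions and is smooth outside $J^+(\overline V)$. Thus an unknown smooth ambient field is allowed. For −1 < s₋ < s₊ < 1, the **diamond** is

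$$D=I^+(\mu(s_-))\cap I^-(\mu(s_+)).$$

**Theorem 1.** There is a dense $G_\delta$ set of sources f ∈ 𝓑, depending only on d and m and containing the explicit series (3) below, with the following property. Let $(M_i,g_i,N_i)$, i = 1,2, be any two systems, and let $u_i$ be waves with source f. Suppose that

$$u_1-u_2\in C^\infty(V).$$

Then g₁ = g₂ on V. Moreover, for all s₋ < s₊ there are a diffeomorphism Ψ: D₁ → D₂, equal to the identity near μ((s₋,s₊)), and a smooth c > 0 such that $\Psi^*g_2=c^2g_1$.

**Theorem 2.** Suppose in addition that $N_i=a_i(x)z^\kappa$, where κ ≥ 2 is an integer and $a_i$ vanishes nowhere. Then

$$a_1=c^{(d+2-\kappa(d-2))/2}\,a_2\circ\Psi\quad\text{on }D_1.$$

In particular, if a₁ = a₂ = 1 and κ ≠ (d+2)/(d−2), then Ψ is an isometry.

The integer m can be arbitrarily large, but it cannot be infinite.

**Theorem 3.** Let u be a wave in a system (M,g,N) with a C^∞ source f supported in $\overline V$, and suppose $D\not\subset\overline V$. There are globally hyperbolic metrics g′, arbitrarily C^∞-close to g and equal to g outside a ball in $D\setminus\overline V$, such that:

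- u is also a wave with source f in (M,g′,N), and the diamond of g′ is D;
- no conformal diffeomorphism (D,g′) → (D,g) is the identity near the axis.

If N(x,0) = 0, every sufficiently small f produces a wave on a given slab {t < T}, which is itself globally hyperbolic. Theorems 1 and 2 also hold for each multiple λf, λ ≠ 0: replace u by u/λ and N by N(x,λz)/λ. So one waveform serves for all spacetimes.

### The method

The key idea comes from [KLLY], which builds on work of Avdonin–Seidman and Cheng–Yamamoto. One adds a countable dense list of experiments into a single input and staggers them so that decoding is triangular. In the k-th time window the later experiments have not started, and the earlier ones are removed by analyticity in time and linearity.

Neither analyticity nor linearity is available here, so we stagger in frequency. At the k-th frequency the later experiments are negligible. The earlier ones cannot be subtracted, but they are so much smoother that they act as a slowly varying background. We expand around this unknown background and show that it cannot hide the interaction of three waves.

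Sums of high-frequency packets were used for a linear equation in [FK]. The use of nonlinear interaction comes from [KLU], and the pairing of four oscillatory waves from [FO, FLO]. The final geometric step is a theorem of [FLO], stated in Section 5.

**Notation.** We write ⟨·,·⟩ for the metric and $(v,w)=\int vw\,d\mathrm{vol}_g$. Fix a splitting M = ℝ×M₀ whose time function t has timelike gradient and Cauchy level sets [BS]. Choose T₀, T₁ with $\overline V\subset\{T_0<t<T_1\}$. We work in {t < T₁}. The set $K=J^+(\overline V)\cap\{t\le T_1\}$ is compact.

## 2. The source and its decoding

Fix a smooth β ≥ 0 on ℝᵈ that is positive exactly on the open unit ball. A **chirp** is a function

$$\psi(x;h)=b(x)e^{i\varphi(x)/h},$$

where b(x) = β((x−a)/r) is supported in V and φ is a real polynomial of degree at most 2. It is **rational** if a, r and the coefficients of φ are rational. A **probe** is a function $p=2\operatorname{Re}\sum_j\psi_j$ formed from one or three rational chirps. There are countably many probes.

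Put L = m+5d+8. Call f ∈ 𝓑 **complete** if, for every probe p and every k ≥ 1, there are $h_k\in(0,1/k)$ and $f_k\in C_c^\infty(V;\mathbb R)$ with

$$\|f_k\|_{C^k}<\log(1/h_k),\qquad \|f-f_k-h_k^L\,p(\cdot\,;h_k)\|_{C^m}<h_k^k. \tag{2}$$

For fixed p and k this condition is open. It is also dense: for $f'\in C_c^\infty(V;\mathbb R)$, the function $f'+h^Lp(\cdot\,;h)$ satisfies it for small h and tends to f′. By Baire's theorem, complete sources form a dense $G_\delta$ set. These are the sources of Theorem 1.

For an explicit example, let $(p_n)$ list every probe infinitely often and put

$$f=\sum_{n\ge1}\tau_n^L\,p_n(\cdot\,;\tau_n). \tag{3}$$

Here τ₀ = 1, and $0<\tau_n<\min(\tau_{n-1},1/n)$ is chosen so small that:

- the n-th term has Cᵐ norm less than $2^{-n}\tau_{n-1}^n$;
- the sum of the preceding terms has Cⁿ norm less than log(1/τₙ).

To obtain (2), take n ≥ k with pₙ = p, let $h_k=\tau_n$, and let $f_k$ be the sum of the first n−1 terms.

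From now on h = h_k → 0, and we suppress k. A sequence of smooth functions is **slow** if each of its Cʳ norms on each compact set is $O(h^{-\delta})$ for every δ > 0. If ρ is slow, $\chi\in C_c^\infty$, and θ is real with dθ ≠ 0 on supp χ, integration by parts gives

$$(\rho,\chi e^{i\theta/h})=O(h^\infty). \tag{4}$$

A **coefficient triple** consists of real slow sequences q₁, q₂, q₃ that converge locally uniformly, with limits $q_l^\infty$. Let E and E′ be the retarded and advanced inverses of P = □_g+q₁. Given a probe p, define

$$w_1=Ep,\qquad w_2=-E(q_2w_1^2),\qquad w_3=-E(q_3w_1^3+2q_2w_1w_2). \tag{5}$$

**Proposition 4 (decoding).** Let u be a wave with complete source f. Let p be a probe, h the sequence from (2), and ε = h^L. There are a slow sequence U and a coefficient triple such that, locally uniformly,

$$q_l=\partial_z^lN(\cdot,u)/l!+O(\varepsilon h^{-d}), \tag{6}$$

$$u=U+\sum_{l=1}^n\varepsilon^lw_l+O\big((\varepsilon h^{-d})^{n+1}\big),\qquad n=1,2,3. \tag{7}$$

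*Proof.* Choose $\zeta\in C_c^\infty(\{t>T_0\})$ equal to 1 near K. Then $u^\flat=(1-\zeta)u$ is smooth on {t ≤ T₁}, and v = ζu solves

$$\Box_gv+\widetilde N(x,v)=f+f^\flat,\qquad v=0\text{ for }t\le T_0. \tag{8}$$

Here $\widetilde N(x,z)=N(x,u^\flat+z)-N(x,u^\flat)$, and $f^\flat=-\Box_gu^\flat-N(x,u^\flat)$ is smooth and supported in supp ζ. The solutions of (8) considered below are supported in the compact set $J^+(\operatorname{supp}\zeta)\cap\{t\le T_1\}$.

Write $\|v\|_r=\sup_t\|v(t)\|_{H^r(M_0)}$, and let E₀ be the retarded inverse of □_g. We use the energy and Moser estimates

$$\|E_0F(t)\|_{H^{r+1}}+\|\partial_tE_0F(t)\|_{H^r}\le C_r\int_{T_0}^t\|F(s)\|_{H^r}\,ds,$$

$$\|\widetilde N(\cdot,v(t))\|_{H^r}\le C(r,\|v\|_{L^\infty})\,\|v(t)\|_{H^r}.$$

Since v is bounded, iterating these in $v=E_0(f+f^\flat-\widetilde N(\cdot,v))$ gives $\|v\|_d<\infty$.

The space Hᵈ of a slice is an algebra that embeds in L^∞, and $\widetilde N$ is locally Lipschitz on it. The contraction principle and Gronwall's inequality therefore give the usual Cauchy stability. For every f′ supported in $\overline V$ and close to f in Cᵈ, equation (8) with f′ in place of f has a solution v[f′] up to time T₁, and

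$$\|v[f']-v[f'']\|_d\le C\|f'-f''\|_{C^d}.$$

For large k set

$$U=u^\flat+v[f_k],\qquad W=v[f_k+\varepsilon p]-v[f_k],\qquad q_l=\partial_z^lN(\cdot,U)/l!.$$

With ω = εh^{−d}, we get $\|W\|_d=O(\omega)$ and $\|u-U-W\|_d=O(h^\infty)$. This proves (6).

The functions $v[f_k]$ are uniformly bounded. The two estimates and Gronwall's inequality thus give

$$\|v[f_k]\|_r+\|\partial_tv[f_k]\|_r\le C_r(1+\|f_k\|_{C^r})$$

for every r. Higher time derivatives are obtained from the equation. By (2), each local Cʳ norm of U is bounded by a polynomial in log(1/h). Hence U and the $q_l$ are slow.

Finally, Taylor's formula gives

$$PW+q_2W^2+q_3W^3=\varepsilon p+O(\omega^4)\quad\text{in }\|\cdot\|_d.$$

Multiplication by $q_l$ and the operator E are uniformly bounded in this norm. Applying E gives W = εw₁+O(ω²). Substituting this back twice gives (7). ∎

The sequence h depends only on f and p. It is therefore the same for all systems.

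## 3. The wave radiated by a chirp

Call a nontrivial compact null geodesic segment **good** if it can be prolonged at both ends to an achronal null segment. An **eikonal** along a null segment is a smooth real function θ near it, with ⟨dθ,dθ⟩ = 0 and with nonzero gradient tangent to the segment. We use the following standard facts; see [BEE, Ch. 9] and [ON, Chs. 10, 14].

**(G1)** A null segment that can be prolonged achronally past one endpoint is good, and goodness is an open condition. Both statements follow from lower semicontinuity of the null cut function. Good segments have no conjugate points.

**(G2)** If y is an interior point of an achronal null segment, no other null geodesic through y meets the segment again. Otherwise a broken null path would make two of its points chronologically related.

**(G3)** Every good segment has an eikonal. Take a timelike curve through a slightly earlier point of the prolongation, and let θ equal the curve parameter on the future light cone of each point of the curve. Absence of conjugate points makes this a smooth function near the segment.

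**(G4)** Every y ∈ D off the axis is joined to μ((s₋,s₊)), in both time directions, by achronal null segments in D. Use the last point of the axis in J⁻(y) and the first in J⁺(y). In particular, the causally convex set D is connected.

For a real phase θ we have

$$P(ae^{i\theta/h})=e^{i\theta/h}\big(-h^{-2}\langle d\theta,d\theta\rangle a+ih^{-1}\mathcal L_\theta a+Pa\big), \tag{9}$$

where $\mathcal L_\theta a=2\langle d\theta,da\rangle+(\Box_g\theta)a$.

Suppose A is slow and supported in a fixed compact set on which ⟨dθ,dθ⟩ ≠ 0. Solving (9) algebraically, order by order, and applying the energy estimate gives, for every J,

$$E(Ae^{i\theta/h})=-h^2\Big(\frac{A}{\langle d\theta,d\theta\rangle}+h\rho\Big)e^{i\theta/h}+O_{L^2}(h^J), \tag{10}$$

with ρ slow and supported in the same set.

Our phases φ are chosen without knowledge of g, so in general they are not eikonals. The next lemma shows that they still radiate geometric optics waves.

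**Lemma 5.** Let σ be a good segment from x_* ∈ V to a later point y. Let σ⁺ be a good prolongation past y, ending at a time T < T₁, and let θ* be an eikonal along σ⁺. There are a polynomial φ* of degree at most 2, with $d\varphi^*(x_*)=d\theta^*(x_*)$, and a neighbourhood Y ⊂ {t < T} of y with the following property.

Let 𝒯 be any compact neighbourhood of σ⁺. If supp b is close enough to x_* and φ is close enough to φ*, then for every coefficient triple the wave $W=E(be^{i\varphi/h})$ satisfies:

1. $W=O(h^\infty)$ in $L^2(\{t<T\}\setminus\mathcal T)$.
2. For every J there is a slow ρ such that
$$W=h^{3/2}(\alpha+h\rho)e^{i\theta/h}+O(h^J)\quad\text{in }L^2(Y),$$
where α and ρ vanish outside 𝒯.
3. The real phase θ depends only on φ, and α depends only on (b,φ). In particular they do not depend on h or the coefficient triple. Both are continuous in φ, with values in C^∞(Y).
4. If φ = φ*, then θ and θ* have the same 2-jet at y. If also b(x_*) ≠ 0, then α(y) ≠ 0.

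The time-reversed statement holds for E′.

*Proof.* Put $t_*=t(x_*)$. Let φ* be the second-order Taylor polynomial at x_* of

$$\theta^*+\tfrac12(t-t_*)^2.$$

*Phases.* For (φ,s) near $(\varphi^*,t_*)$, solve the eikonal equation for Φ(·,s) with Φ = φ on {t = s} near x_*. Choose the root for which $d_x\Phi$ is near $d\theta^*(x_*)$.

At $(\varphi^*,t_*)$ these Cauchy data agree with those of θ* to second order at x_*. The two families of characteristics therefore have the same linearization along σ⁺. So there are no focal points on σ⁺, and $\Phi(\cdot,t_*)$ has the same 2-jet as θ* along σ⁺. By the inverse function theorem, Φ is defined on a fixed neighbourhood of σ⁺ for all nearby (φ,s), and is smooth in (x,s,φ).

Let X(x,s) be the point where the ray of Φ(·,s) through x meets {t = s}. Differentiating the eikonal equation in s shows that ∂ₛΦ is constant on rays. Hence

$$\partial_s\Phi(x,s)=r(X(x,s)),\qquad r(x):=(\partial_s\Phi)(x,t(x)).$$

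Differentiating Φ(x,t(x)) = φ(x) shows that r is the small root of ⟨dφ−r dt, dφ−r dt⟩ = 0. This root is simple, because ⟨dθ*,dt⟩ ≠ 0. For φ = φ* it follows that $r=t-t_*+O(|x-x_*|^2)$, and so

$$\partial_s\Phi(x,s)=s-t_*+O(|X(x,s)-x_*|^2).$$

Since $X(y,t_*)=x_*$, we obtain

$$\partial_s\Phi=0,\qquad\partial_s^2\Phi=1,\qquad d_x\partial_s\Phi=0\qquad\text{at }(y,t_*,\varphi^*). \tag{11}$$

*Amplitudes.* On {t < T} consider

$$\widetilde W(x)=h\int_{s<t(x)}a(x,s)e^{i\Phi(x,s)/h}\,ds,\qquad a=\sum_{l=0}^Jh^la_l.$$

Differentiation gives

$$P\widetilde W=h\int_{s<t}P(ae^{i\Phi/h})\,ds+e^{i\varphi/h}\big[i\Lambda a+h\mathcal Ra\big]_{s=t},$$

where

$$\Lambda=2\langle dt,d_x\Phi\rangle+\langle dt,dt\rangle\partial_s\Phi,\qquad \mathcal Ra=2\langle dt,d_xa\rangle+(\Box_gt)a+\langle dt,dt\rangle\partial_sa.$$

The function Λ is nonzero near $(x_*,t_*)$. We can therefore solve, successively,

$$\mathcal L_\Phi a_0=0,\qquad i\Lambda a_0|_{s=t}=b,$$

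$$\mathcal L_\Phi a_l=iPa_{l-1},\qquad i\Lambda a_l|_{s=t}=-\mathcal Ra_{l-1}|_{s=t}.$$

The amplitude a₀ is independent of h and q₁, and all the $a_l$ are slow. They are supported where X(x,s) ∈ supp b. Under our closeness assumptions these rays stay in the interior of 𝒯, and in the domain of Φ, up to time T.

Thus $\widetilde W$ extends smoothly by zero to {t < T}, vanishes in the past, and satisfies $P\widetilde W=be^{i\varphi/h}+O(h^J)$. The energy estimate gives $W-\widetilde W=O(h^J)$ in L². This proves 1.

*Integration in s.* By (11) we can fix Y and an interval of s around t_* on which t > s and ∂ₛ²Φ ≥ 1/2, and on which ∂ₛΦ(x,·) has exactly one zero s(x). This holds for all x ∈ Y and all φ near φ*. Stationary phase [H, Theorem 7.7.5] gives 2 and 3, with

$$\theta(x)=\Phi(x,s(x)),\qquad\alpha(x)=e^{i\pi/4}(2\pi/\partial_s^2\Phi)^{1/2}\,a_0\big|_{s=s(x)}.$$

Statement 4 follows from (11) and the homogeneous transport equation for a₀. ∎

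**Corollary 6.** Let u be a wave with complete source. Let y, with t(y) < T₁, be the future endpoint of a good segment starting in V. Then u is not smooth in any neighbourhood of y.

*Proof.* By (G3) and Lemma 5 there is a rational chirp ψ for which α(y) ≠ 0 and dθ(y) ≠ 0. Use the probe 2 Re ψ in (7) with n = 1. By (4), neither U nor the conjugate wave contributes to the following limit:

$$\varepsilon^{-1}h^{-3/2}(u,\chi e^{-i\theta/h})\longrightarrow\int\chi\alpha\,d\mathrm{vol}_g. \tag{12}$$

This holds for every smooth χ supported near y. If u were smooth near y, the limit would vanish for all χ supported close enough to y, contradicting α(y) ≠ 0. ∎

## 4. Interaction of three chirps

Let ν₀,…,ν₃ be nonzero null covectors at points x₀,…,x₃ of V. For j = 1,2,3, let γⱼ be the future null ray from xⱼ tangent to νⱼ. Let γ₀ be the past null ray from x₀ tangent to ν₀. Rays include their initial points. We will use the condition

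$$\text{none of }\gamma_1,\gamma_2,\gamma_3\text{ passes through }x_0\text{ tangent to }\nu_0. \tag{13}$$

A chirp is **δ-close** to ν if {(x,dφ(x)) : x ∈ supp b} lies within distance δ of ν in V×ℝᵈ.

Given chirps ψ₀,…,ψ₃, put $p=2\operatorname{Re}(\psi_1+\psi_2+\psi_3)$ and $v_j=2\operatorname{Re}E\psi_j$. Then w₁ = v₁+v₂+v₃. The part of $q_3w_1^3+2q_2w_1w_2$ that involves all three indices is

$$Q=6q_3v_1v_2v_3-4q_2\sum_{(i,j,l)\text{ cyclic}}v_l\,E(q_2v_iv_j). \tag{14}$$

**Lemma 7 (localization).** Assume (13). Let $\chi\in C_c^\infty$ equal 1 near γ₀∩γ₁∩γ₂∩γ₃; if this set is empty, χ = 0 is allowed. There is δ > 0 such that, whenever each ψⱼ is δ-close to νⱼ, every coefficient triple satisfies

$$(w_1,\psi_0)=O(h^\infty),\qquad(w_2,\psi_0)=O(h^\infty),$$

$$(w_3,\psi_0)=-(\chi Q,E'\psi_0)+O(h^\infty).$$

No assumption on caustics is made.

*Proof.* All sequences here have local Cʳ norms that are polynomially bounded in 1/h, by energy estimates. Let Σ(w) be the union of the zero section and the semiclassical wavefront set of w [DZ, Appendix E]. For a set S of covectors, let $S^\to$ be the union of S and the future flow-out of its nonzero null elements. We use four rules.

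- **(a)** $\Sigma(be^{i\varphi/h})$ lies in the union of the zero section and the graph of dφ over supp b. For a slow sequence, Σ is the zero section.
- **(b)** Σ(ww′) ⊂ Σ(w)+Σ(w′), the sum being fibrewise.
- **(c)** $\Sigma(EF)\subset\Sigma(F)^\to$ if F is supported in K.
- **(d)** $(w,be^{i\varphi/h})=O(h^\infty)$ if Σ(w) misses the graph of −dφ over supp b.

The sequences in (a) have no wavefront set at fibre infinity, and operations (b) and (c) preserve this property. Rules (a) and (d) follow by nonstationary phase. Rule (b) follows by convolving localized Fourier transforms.

For (c) we must account for the dependence of q₁ on h. Put w = EF, and let 𝒪 be the complement of $\Sigma(F)^\to$ in the fibre-compactified cotangent bundle. Each point of 𝒪 is either elliptic for h²□_g, or lies on a bicharacteristic whose past stays in 𝒪 and reaches {t < T₀}, where w = 0. We have

$$h^2\Box_gw=h^2F-h^{3/2}(h^{1/2}q_1)w,$$

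and $h^{1/2}q_1$ is bounded in C^∞. Suppose $w=O(h^a)$ in $H_h^s$ microlocally on 𝒪. The elliptic and propagation estimates [DZ, Theorems E.33 and E.47] then give $w=O(h^{a+1/2})$ in $H_h^{s+1}$ microlocally on 𝒪. Iteration proves (c).

Let Zⱼ consist of the zero section and all covectors tangent to γⱼ. For I ⊂ {1,2,3} put $Z_I=\sum_{j\in I}Z_j$. Null geodesics do not intersect themselves, so the fibres of $Z_I$ are vector spaces. A combination of two nonproportional null covectors is null only if one coefficient vanishes. Together with (13), this gives

$$Z_I^\to=Z_I\quad\text{and}\quad-\nu_0\notin Z_I\qquad\text{if }|I|\le2. \tag{15}$$

Expand (5) multilinearly in v₁, v₂, v₃. For each term, rules (a)–(c) bound Σ by a set $\Sigma_\delta$. This set is built from the zero section and the closed δ-balls about ±νⱼ by finitely many sums and flow-outs. It is the union of the zero section and a compact set over K, because null geodesics cross K in bounded normalized affine time. By compactness, these operations commute with the decreasing intersection as δ → 0.

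For a term involving only indices in I, with |I| ≤ 2, we get $\bigcap_\delta\Sigma_\delta\subset Z_I$. By (15) and (d), its pairing with ψ₀ is $O(h^\infty)$ for small δ.

Only the term −EQ remains. For E((1−χ)Q), the limiting set lies in the zero section together with

$$\big(Z_{\{1,2,3\}}|_{\operatorname{supp}(1-\chi)}\big)^\to.$$

A point of γ₀ ∩ supp(1−χ) misses at least one of γ₁, γ₂, γ₃. By (15), this limiting set does not contain −ν₀. So this term is also negligible for small δ. Finally, (E(χQ),ψ₀) = (χQ,E′ψ₀). ∎

A **configuration at y** consists of good segments σ₁, σ₂, σ₃ from points xⱼ ∈ V to y, and a good segment σ₀ from y to a point x₀ ∈ V. All four are future-directed. Their tangent lines at y must be pairwise distinct and span a three-dimensional space.

**Proposition 8 (the signal).** Given a configuration at y, there are nonzero covectors νⱼ at xⱼ, tangent to σⱼ, with the following property. For every δ > 0 and every neighbourhood Y of y, there exist

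- rational chirps ψⱼ that are δ-close to νⱼ,
- a point y′ ∈ Y, a real number ϑ, and constants A, B ≠ 0,

such that, for every coefficient triple, (w₁,ψ₀) and (w₂,ψ₀) are $O(h^\infty)$ and

$$h^{-6-d/2}e^{-i\vartheta/h}(w_3,\psi_0)\longrightarrow A\,q_3^\infty(y'). \tag{16}$$

If $q_3=O(h^{3+d/2})$ on Y, then also

$$h^{-8-d/2}e^{-i\vartheta/h}(w_3,\psi_0)\longrightarrow B\,q_2^\infty(y')^2. \tag{17}$$

*Proof. Step 1: geometry.* A plane contains at most two null lines, so any three of the four tangent lines are independent. Hence there are nonzero covectors ηⱼ at y, tangent to σⱼ, with η₀+η₁+η₂+η₃ = 0. By (G3), choose eikonals $\theta_j^*$ along slight prolongations $\sigma_j^+$ with $d\theta_j^*(y)=\eta_j$. Put $\nu_j=d\theta_j^*(x_j)$.

We may assume that the critical point y of $\sum_j\theta_j^*$ is nondegenerate. To arrange this, take coordinates x′ centred at y on the slice {t = t(y)}. For j = 0,1, add τ|x′|² to the Cauchy data of $\theta_j^*$ on this slice. For small τ the result is still an eikonal along $\sigma_j^+$, with the same covector there.

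The Hessian at y changes by τGⱼ. The form Gⱼ is positive definite on the slice, and it annihilates the tangent of σⱼ by the differentiated eikonal equation. Thus G₀+G₁ is positive definite, and the total Hessian is invertible for all small τ > 0.

By (G2), the segments $\sigma_j^+$ meet pairwise only at y. Also γ₀∩γ₁ = {y}, because a later common point would lie on σ₀ and an earlier one on σ₁. Condition (13) holds because the four geodesics are distinct.

*Step 2: choice of chirps.* Apply Lemma 5 to σ₁, σ₂, σ₃, and its time reverse to σ₀. Write θⱼ and αⱼ for the resulting phases and amplitudes, and put Θ = θ₀+θ₁+θ₂+θ₃.

Take a small neighbourhood Y₀ of y, with compact closure inside Y and inside the four neighbourhoods of Lemma 5. For $\varphi_j=\varphi_j^*$ we can arrange that, on $\overline{Y_0}$:

- Θ has exactly one critical point, and it is nondegenerate;
- the other seven phases θ₀±θ₁±θ₂±θ₃ have no critical point;
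- ⟨dθᵢ±dθⱼ, dθᵢ±dθⱼ⟩ ≠ 0 for 1 ≤ i < j ≤ 3.

The second property uses the independence of η₁, η₂, η₃. The third uses ⟨ηᵢ,ηⱼ⟩ ≠ 0.

Choose $\chi\in C_c^\infty(Y_0)$ equal to 1 near y. Choose the neighbourhoods 𝒯ⱼ so that their pairwise intersections lie in Y₀. Next choose rational bumps bⱼ with very small supports and bⱼ(xⱼ) > 0. Finally choose rational φⱼ very close to $\varphi_j^*$.

Then Lemmas 5 and 7 apply, and the three properties persist. The critical point y′ of Θ is so close to y that χ(y′) = 1 and α(y′) ≠ 0, where α = α₀α₁α₂α₃.

*Step 3: evaluation.* Let 1 ≤ i < j ≤ 3. By Lemma 5, up to a time later than Y₀ and modulo $O(h^J)$, the product $q_2v_iv_j$ is a sum of four oscillatory terms. Their phases are ±θᵢ±θⱼ and their amplitudes are supported in 𝒯ᵢ∩𝒯ⱼ. So (10) computes $E(q_2v_iv_j)$ on Y₀.

Insert this in (14). By (4), only the phase Θ contributes, and

$$(w_3,\psi_0)=-h^6\int\chi e^{i\Theta/h}\Big[6q_3(\alpha+h\rho)+4h^2\big(q_2^2S\alpha+h\rho'\big)\Big]d\mathrm{vol}_g+O(h^J).$$

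Here J is arbitrary, ρ and ρ′ are slow, and

$$S=\frac1{s_{12}}+\frac1{s_{13}}+\frac1{s_{23}},\qquad s_{ij}=\langle d\theta_i+d\theta_j,d\theta_i+d\theta_j\rangle.$$

Each dθⱼ is null, since in Lemma 5 we have $d\theta=d_x\Phi$ at s = s(x). At y′ it follows that $s_{12}+s_{13}+s_{23}=\langle d\theta_0,d\theta_0\rangle=0$. Therefore

$$S(y')=-\frac{s_{12}^2+s_{13}^2+s_{23}^2}{2s_{12}s_{13}s_{23}}\ne0.$$

For a slow amplitude a, stationary phase gives

$$\int\chi ae^{i\Theta/h}\,d\mathrm{vol}_g=h^{d/2}e^{i\Theta(y')/h}\big(Ca(y')+O(h^{1/2})\big),\qquad C\ne0.$$

This proves (16), with ϑ = Θ(y′) and A = −6Cα(y′). If $q_3=O(h^{3+d/2})$ on Y, the q₃ term is $o(h^{8+d/2})$ by the trivial bound. This gives (17), with B = −4CS(y′)α(y′). ∎

## 5. Proof of Theorem 1

Let f be complete and suppose that u₁−u₂ is smooth in V.

### The metric in V

Fix x ∈ V and a rational covector ξ with ⟨ξ,ξ⟩ ≠ 0 at x for both metrics. Use the probe 2b cos(ξ·x/h), with b supported near x. By (4), (7) and (10),

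$$\varepsilon^{-1}h^{-2}\int u_i\,b\,e^{-i\xi\cdot x/h}\,dx\longrightarrow-\int\frac{b^2}{g_i^{-1}(\xi,\xi)}\,dx.$$

The two limits agree because u₁−u₂ is smooth. Shrinking b gives $g_1^{-1}(\xi,\xi)=g_2^{-1}(\xi,\xi)$ at x, for a dense set of ξ. Thus g₁ = g₂ on V. The time orientations agree on μ, hence on V.

### Intersections in M₁ are intersections in M₂

**Proposition 9.** Take a configuration in M₁. The four rays γ₀,…,γ₃ in M₂ with the same initial points and directions in V have a common point.

*Proof.* The conclusion is a closed condition on the initial points and directions. Indeed, common points lie in the compact set $J^+(\overline V)\cap J^-(\overline V)$ of M₂, and their affine parameters are locally bounded. We may therefore make arbitrarily small perturbations of the configuration. We make two.

*First perturbation.* Put $n_l(x)=\partial_z^lN_1(x,u_1(x))$. We arrange that the vertex y has a neighbourhood Y on which one of the following holds:

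- **(i)** n₃ vanishes nowhere;
- **(ii)** n₃ ≡ 0 and n₂ vanishes nowhere.

By parallel transport of the four directions and (G1), every point near y is the vertex of a nearby configuration. By Corollary 6, u₁ is smooth on no open set near y.

Suppose neither alternative can be achieved. Then n₂ ≡ n₃ ≡ 0 on a small open set O containing y. By (N), there is a least l ≥ 2 with $n_l\not\equiv0$ on O, and l ≥ 4. The continuous function u₁ satisfies $\partial_z^{l-1}N_1(x,u_1(x))=0$ on O. Near a point where $n_l\ne0$, the implicit function theorem makes u₁ smooth. This is a contradiction.

*Second perturbation.* We arrange that (13) holds in M₂. The rays γ₁, γ₂, γ₃ of M₂ meet V in countably many arcs. Since g₁ = g₂ on V, each arc lies on exactly one inextendible geodesic of M₁.

The span of the four directions at y is a Lorentzian three-space, so its null lines form a circle. Moving the direction of σ₀ slightly along this circle gives uncountably many different geodesics of M₁. Choose one that contains none of the arcs.

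*Comparison.* Suppose the four rays in M₂ have no common point. Take the covectors and chirps of Proposition 8 in M₁, with δ so small that Lemma 7 applies in M₂ with χ = 0. Then (4) and (7) give

$$(u_2,\psi_0)=O(\varepsilon^4h^{-4d})=o(\varepsilon^3h^{8+d/2}),$$

because L > 8+9d/2.

In M₁ use (16) in case (i). In case (ii), formula (6) gives $q_3=O(h^{L-d})$ on Y, so (17) applies. In both cases

$$|(u_1,\psi_0)|\ge c_0\,\varepsilon^3h^{8+d/2}$$

for some c₀ > 0 and all large k. But $(u_1-u_2,\psi_0)=O(h^\infty)$ by (4). This is a contradiction. ∎

The same statement holds with M₁ and M₂ exchanged.

### Reconstruction

We now state the geometric theorem that we use. Let $\mu_{\rm in}$ and $\mu_{\rm out}$ be disjoint compact future-directed timelike paths, running from $p_{\rm in}^-$ to $p_{\rm in}^+$ and from $p_{\rm out}^-$ to $p_{\rm out}^+$. Assume

$$p_{\rm out}^+\notin I^+(p_{\rm in}^+),\qquad p_{\rm in}^-\notin J^-(p_{\rm out}^-). \tag{18}$$

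Let $\Omega_{\rm in}$ and $\Omega_{\rm out}$ be sufficiently thin Fermi-coordinate tubes around slight prolongations of these paths. Consider quadruples of future null vectors, the zeroth based in $\Omega_{\rm out}$ and the other three in $\Omega_{\rm in}$. Each quadruple defines a past ray γ₀ and future rays γ₁, γ₂, γ₃. A set R of quadruples is a **three-to-one scattering relation** if:

- **(R1)** the four rays of each quadruple in R have a common point;
- **(R2)** R contains every quadruple whose four geodesics are distinct and whose rays meet, each strictly before its first cut point, with the tangent of γ₀ in the span of the other three tangents.

**Theorem** ([FLO], Definition 1.2 and Theorem 1.3 of the arXiv version). Suppose two smooth globally hyperbolic manifolds of dimension at least 3 contain isometrically identified copies of these paths and tubes. Suppose the same set R is a three-to-one scattering relation for both. Then the two sets $I^+(p_{\rm in}^-)\cap I^-(p_{\rm out}^+)$ are conformally diffeomorphic, by a map that agrees with the identifications on the tubes.

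To apply it, take 0 < η ≪ η′ ≪ 1 and set

$$\mu_{\rm in}(s)=(s,\eta(s-s_-),0,\dots,0),\qquad s_-\le s\le s_++\eta',$$

$$\mu_{\rm out}(s)=(s,\eta(s-s_+),0,\dots,0),\qquad s_--\eta'\le s\le s_+.$$

These paths are disjoint and timelike, with $p_{\rm in}^-=\mu(s_-)$ and $p_{\rm out}^+=\mu(s_+)$. Within V we have $p_{\rm in}^+\in I^+(p_{\rm out}^+)$ and $p_{\rm in}^-\in I^+(p_{\rm out}^-)$. By causality, (18) holds in both manifolds. Thin tubes lie in V and are the same for both metrics.

Let R be the set of quadruples whose rays have a common point in M₁ and also have one in M₂. Then (R1) holds in both manifolds.

By (G1), a quadruple as in (R2), for either manifold, comes from a configuration or is a limit of quadruples that do. A limit is needed only when some xⱼ equals the vertex; then move xⱼ slightly away from it along its geodesic. Proposition 9 and the closedness noted in its proof give (R2) in both manifolds.

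We obtain a conformal diffeomorphism Ψ: D₁ → D₂ that is the identity on $\Omega_{\rm in}\cap D_1$. In dimension at least 3, two conformal maps on a connected manifold that agree on an open set agree everywhere [K]. Both Ψ and the inclusion are conformal maps V∩D₁ → M₂. For s slightly above s₋, the points $\mu_{\rm in}(s)$ and μ(s) lie in the same component of V∩D₁. Hence Ψ is the identity on the component V₀ that contains μ((s₋,s₊)). ∎

## 6. Proof of Theorem 2

On V₀ we have Ψ = id and c = 1. Since D₁ is connected, Ψ preserves time orientation. On D₁ put

$$\tilde u=c^{(d-2)/2}\,u_2\circ\Psi,\qquad\tilde a=c^{(d+2-\kappa(d-2))/2}\,a_2\circ\Psi.$$

There is a smooth function r on D₁ such that

$$\Box_{c^2g_1}\big(c^{-(d-2)/2}w\big)=c^{-(d+2)/2}(\Box_{g_1}+r)w.$$

For a probe supported in V₀, pull back the expansion (7) of u₂ and multiply it by $c^{(d-2)/2}$. The result is an expansion of $\tilde u$ of the form (5), (7) for the metric g₁. The probe is unchanged, and the coefficients are

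$$\tilde q_1=c^2q_1\circ\Psi+r,\qquad\tilde q_l=c^{(d+2-l(d-2))/2}\,q_l\circ\Psi\quad(l=2,3).$$

Since D₁ is causally convex, the expansion on a compact subset of D₁ involves these coefficients only on a compact subset of D₁. After a cutoff they form a coefficient triple on M₁. For l = 2,3 with l ≤ κ, their limits are $\binom\kappa l\tilde a\,\tilde u^{\kappa-l}$.

Every y ∈ D₁ off the axis is the vertex of a configuration with endpoints in V₀. To see this, shorten the two segments of (G4) slightly at their ends on the axis. By (G1) this gives good segments σ₁ and σ₀. Perturb one of them, if necessary, so that their tangent lines at y differ. Then choose σ₂ and σ₃ near σ₁, with directions in a three-space containing those two lines.

Apply Proposition 8 to both expansions. The point y′ and the constants A, B, ϑ are the same for both, and $(u_1-\tilde u,\psi_0)=O(h^\infty)$. The two limits in (16) therefore agree. When κ = 2 both cubic coefficients vanish, and the two limits in (17) agree. Since y′ can be arbitrarily close to y, continuity gives, on all of D₁,

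$$a_1^2=\tilde a^2\quad(\kappa=2),\qquad a_1u_1^{\kappa-3}=\tilde a\,\tilde u^{\kappa-3}\quad(\kappa\ge3).$$

**Case κ = 3.** The second identity is the claim.

**Case κ ≥ 4.** By Corollary 6, the points y off the axis with u₁(y) ≠ 0 are dense in D₁. Near such a point, $\tilde u=\lambda u_1$ with λ continuous and $\lambda^{\kappa-3}=a_1/\tilde a$. Hence λ is smooth. Formula (12) holds for both u₁ and $\tilde u$, with the same θ and α. Thus ∫χα = ∫χλα for all χ supported near y. So λ(y) = 1, and $a_1=\tilde a$ by density.

**Case κ = 2.** On V₀ both u₂−u₁ and

$$a_2u_2^2-a_1u_1^2=\Box_{g_1}(u_1-u_2)$$

are smooth. Suppose a₁ ≠ a₂ on an open subset of V₀. There u₁ is a continuous root of a monic quadratic with smooth coefficients. The discriminant is either nonzero somewhere or identically zero, and in both cases u₁ is smooth on some open set. This contradicts Corollary 6. Hence $a_1=\tilde a$ on V₀. Since D₁ is connected and $a_1/\tilde a=\pm1$, equality holds on D₁. ∎

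## 7. Proof of Theorem 3

The bootstrap in the proof of Proposition 4 shows that u is smooth. We perturb g while preserving both the volume form and grad u. This preserves □_g u.

There is a small closed coordinate ball $B\subset D\setminus\overline V$ on which one of the following two cases holds. Let χ ≥ 0 be smooth, supported in B and positive at its centre.

- *⟨du,du⟩ vanishes nowhere.* Choose unit vector fields X and X′, orthogonal to each other and to grad u, with X spacelike. Set
$$g_\lambda^{-1}=g^{-1}+(e^{\lambda\chi}-1)X\otimes X+\langle X',X'\rangle(e^{-\lambda\chi}-1)X'\otimes X'.$$
- *grad u is a multiple of a nowhere vanishing null field X.* This includes the case du = 0. Set
$$g_\lambda^{-1}=g^{-1}+\lambda\chi\,X\otimes X.$$

In both cases $\det g_\lambda=\det g$ and $g_\lambda^{-1}du=g^{-1}du$. So u solves (1) for $g_\lambda$.

For small λ, the function t still has timelike gradient and Cauchy level sets, so $g_\lambda$ is globally hyperbolic. The ball B remains in $I^+(\mu(s_-))\cap I^-(\mu(s_+))$. The metric is unchanged outside B, so the diamond is unchanged.

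The tensor $H=\partial_\lambda g_\lambda^{-1}|_{\lambda=0}$ has rank 1 or 2 at the centre of B. It is therefore not a multiple of g⁻¹, and H(ξ,ξ) ≠ 0 for some null covector ξ there. Let γ: [0,1] → D be a short arc of the corresponding null geodesic, passing through the centre, and let ξ(s) be its covector. Shrink B and supp χ so that the endpoints of γ lie outside B and H(ξ(s),ξ(s)) does not change sign.

Let $\gamma_\lambda$ be the null geodesic of $g_\lambda$ with the same initial data as γ, and put $J=\partial_\lambda\gamma_\lambda|_{\lambda=0}$. Differentiating the null condition in λ and using Hamilton's equations for $\frac12g_\lambda^{-1}(\xi,\xi)$ gives

$$\frac d{ds}\,\xi(J)=\tfrac12H(\xi,\xi).$$

Hence ξ(J) ≠ 0 at s = 1, so J(1) is not tangent to γ. It follows that, for all small λ ≠ 0, the point $\gamma_\lambda(1)$ does not lie on the inextendible geodesic containing γ.

Now suppose Ψ: (D,g_λ) → (D,g) is conformal and equals the identity near the axis. By the rigidity used in Section 5, it is the identity on the connected set D∖B. It maps $\gamma_\lambda$ to an unparametrized null geodesic of g that starts along γ, and it fixes $\gamma_\lambda(1)$. This is a contradiction. So g′ = g_λ has the required properties. ∎
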